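\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention*}{Convention}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mcg}{Mcg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title{A distance formula for surface homeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The homeomorphism group of a closed surface carries a canonical word metric. We determine this metric up to quasi-isometry in genus at least two. At each point of the surface, a homeomorphism defines a mapping class of the once-punctured surface, and its word length is comparable to the largest word length of these classes. This gives a Masur--Minsky distance formula for $\Homeo(S)$ in which a single moving puncture suffices. As an application, we characterise dynamically the homeomorphisms whose powers grow linearly.
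\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Distances in Mapping Class Groups}
The study of mapping class groups through curve graphs rests on three theorems: the hyperbolicity of the curve graph \cite{MM1}, the description of its Gromov boundary \cite{Klarreich}, and the distance formula of Masur and Minsky \cite{MM2}. The last of these expresses word length as a sum of distances in curve graphs of subsurfaces. It is what turns information about curves into information about the group.

For homeomorphism groups, Bowden, Hensel and Webb introduced the fine curve graph, proved that it is hyperbolic \cite{BHW1}, and began the description of its boundary \cite{BHW2}. In this paper we prove a counterpart of the third theorem.

\subsection*{Geometry of Homeomorphism Groups}
Let $S$ be a closed oriented surface of genus $g\geq 2$, and let $\Homeo(S)$ be its group of orientation-preserving homeomorphisms. Cover $S$ by the interiors of finitely many closed disks. The homeomorphisms supported in one of these disks, together with finitely many homeomorphisms whose classes generate $\Mcg(S)$, generate $\Homeo(S)$. We write $|f|$ for the word length. By work of Mann and Rosendal \cite{MR}, the resulting quasi-isometry type depends only on the topological group, and every continuous isometric action has coarsely Lipschitz orbit maps.

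Militon \cite{Militon} computed the intrinsic word metric of the identity component $\Homeo_0(S)$: it is comparable to the maximal displacement in the universal cover. This does not compute $|f|$, even for $f\in\Homeo_0(S)$. For example, conjugating a point push by the $n$th power of a pseudo-Anosov gives an element of length $O(n)$ whose displacement is exponential in $n$. Some of the tools surrounding the distance formula already have fine versions. Hensel and Le Roux \cite{HLR} introduce fine markings and twist numbers on the torus and prove a marking graph estimate there, and Jia and Long \cite{JL} construct fine projection complexes. We are not aware of an earlier formula for $|f|$ in higher genus.

\subsection*{A Distance Formula with One Puncture}
Put $\pi=\pi_1(S,p)$ and $\Gamma=\Mcg(S\setminus p)=\Aut^+(\pi)$, and fix a word length $|\cdot|_\Gamma$ on $\Gamma$. We regard $\pi$ as the point-pushing subgroup of $\Gamma$. Fix a hyperbolic metric on $S$ and a bounded Borel set $D\subset\wt S$ containing exactly one lift $\wt x$ of each $x\in S$.

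Given $f\in\Homeo(S)$ and $x\in S$, a unique lift of $f$ sends $\wt x$ into $D$. Let $f_x\in\Gamma$ be the automorphism of the deck group that this lift induces. In other words, $f_x$ is the class of $f\colon (S,x)\to(S,f(x))$, once both marked points have been moved to $p$ along short paths. Cocycles of this kind are familiar from the work of Gambaudo and Ghys \cite{GG}. Set
\[ \|f\|=\max_{x\in S}|f_x|_\Gamma . \]

\begin{theorem}[One Puncture Suffices]\label{thm:main}
There is a constant $C$ such that every $f\in\Homeo(S)$ satisfies
\[ \tfrac1C\,\|f\|-C\ \leq\ |f|\ \leq\ C\,\|f\|+C. \]
\end{theorem}

We write $\asymp$ for such a comparison, and put $[t]_R=t$ if $t\geq R$ and $[t]_R=0$ otherwise. Applying the distance formula \cite[Theorem 6.12]{MM2} to $\Gamma$ gives the following.

\begin{corollary}[Distance Formula]
Let $\mu$ be a complete marking of $S\setminus p$ in the sense of \cite{MM2}. For each sufficiently large $R$,
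\[ |f|\ \asymp\ \max_{x\in S}\ \sum_{Z\subseteq S\setminus p}\big[d_Z(\mu,f_x\mu)\big]_R \]
uniformly in $f\in\Homeo(S)$. The sum is over isotopy classes of essential subsurfaces, including annuli.
\end{corollary}

A common way to study a homeomorphism with mapping class techniques is to puncture the surface at more and more points. The constants in the classical distance formula depend on the number of punctures, so this does not give a formula for $|f|$. Theorem~\ref{thm:main} says that one puncture is enough, provided that it may be placed anywhere. The statement fails on the torus, where $\Gamma$ does not detect point pushing.

\subsection*{Growth of Powers}
Let $f\in\Homeo_0(S)$, and let $\wt f$ be the lift commuting with $\pi$. An orbit \emph{follows a closed geodesic at positive speed} if $d(\wt f^n(\wt x),\gamma(vn))=o(n)$ for some $v>0$ and some lift $\gamma$ of a closed geodesic.

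\begin{theorem}\label{thm:growth}
Let $f\in\Homeo(S)$.
\begin{enumerate}[i)]
\item Up to a multiplicative constant independent of $f$, the stable length $\lim|f^n|/n$ equals the maximum, over all ergodic $f$-invariant probability measures $\rho$, of the drift $\lim\frac1n\int|(f^n)_x|_\Gamma\,d\rho(x)$.
\item The stable length is positive if and only if either the mapping class of $f$ has infinite order, or some positive power of $f$ lies in $\Homeo_0(S)$ and has an orbit following a closed geodesic at positive speed.
\end{enumerate}
\end{theorem}

Thus rotation along an irrational lamination, which forces linear growth in $\Homeo_0(S)$, does not force it in $\Homeo(S)$.

\subsection*{Strategy of the Proof}
The lower bound in Theorem~\ref{thm:main} is elementary. For the upper bound we fix an arc system $\nu$, and move the graph $f(\nu)$ back to $\nu$ in steps of bounded length. Each edge of an intermediate graph meets a finite set of lifts of $\nu$, and we measure the radius of that set inside $\Gamma$. If a set fits into another in many different ways, then its radius is definitely smaller. We can therefore lower the radii by closing up long arcs of $\nu$ with suitable transversals. This resembles Rauzy--Veech induction and the closing of long leaf segments in \cite{BHW2}, from which we also take the notion of size.

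The main difficulty is twisting. A homeomorphism can twist about any number of parallel curves, and these twists have to be undone simultaneously. We therefore allow the intermediate graphs to have complementary annuli, untwist all of these at a fixed speed, and keep account of the twisting that remains.

\section{Background and a Radius Function}

\subsection{Bounded sets}
We use Militon's theorem in the following form.

\begin{theorem}[{\cite[Section 3]{Militon}}]\label{thm:militon}
On $\Homeo_0(S)$, word length with respect to the disk-supported generators is comparable to $\diam\wt f(D)$.
\end{theorem}

A set of homeomorphisms on which $\diam\wt f(D)$ is bounded meets only finitely many mapping classes. It is therefore bounded in $\Homeo(S)$, and this is all we need from the theorem.

The identity $(fh)_x=f_{h(x)}h_x$ gives $\|fh\|\leq\|f\|+\|h\|$. Since $\|\cdot\|$ is bounded on the generators, the lower bound in Theorem~\ref{thm:main} follows.

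\subsection{The radius of a finite set}
The next theorem is due to Bestvina, Bromberg and Fujiwara. The quasimedian property was proved by Hagen and Petyt.

\begin{theorem}[{\cite[Theorem C]{BBF}, \cite[Theorem 3.1]{HP}}]
There are a finite-index normal subgroup $\Gamma_0<\Gamma$, hyperbolic geodesic spaces $\mathcal H_1,\dots,\mathcal H_N$ on which $\Gamma_0$ acts isometrically, and a $\Gamma_0$-equivariant quasi-isometric embedding $(\phi_j)\colon\Gamma\to\prod\mathcal H_j$ which is quasimedian. In particular, any $x,y,z\in\Gamma$ have a median in $\Gamma$ whose image in each $\mathcal H_j$ is uniformly close to a centre of the triangle $\phi_j(x),\phi_j(y),\phi_j(z)$.
\end{theorem}

For a nonempty finite set $X\subset\Gamma$ put
\[ r_0(X)=\inf_{o\in\Gamma}\sum_j\max_{x\in X}d(\phi_j(o),\phi_j(x)),\qquad r(X)=\max_{\psi\in\Gamma}r_0(\psi X), \]
and put $r(\emptyset)=0$. The \emph{radius} $r$ is left-invariant, monotone under inclusion, zero on singletons, and comparable to the diameter.

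\begin{lemma}[Radius Lemma]\label{lem:radius}
There are $c_0,C_0>0$ with the following property. Suppose that $F\subset\pi$ is finite and nonempty, and that $\emptyset\neq B\subset hX$ for all $h\in F$. Then
\[ r(B)\leq r(X)-c_0\log\#F+C_0. \]
If $F\subset\langle a\rangle$, where $a\in\pi$ represents an essential simple closed curve, then
\[ r(B)\leq r(X)-c_0\,\#F+C_0. \]
\end{lemma}

\begin{proof}
After discarding all but a definite proportion of $F$, we may assume that it lies in one coset of $\Gamma_0$. Fix $\psi\in\Gamma$ and $h_1\in F$. Choose $o$ realising $r_0(\psi h_1X)$ to within $1$, and let $R_j$ be the corresponding summands. For $h\in F$ put $o_h=\psi hh_1^{-1}\psi^{-1}o$. By equivariance, $\phi_j(\psi B)$ lies in the $R_j$-ball about $\phi_j(o_h)$.

The points $o_h$ are distinct, so two of them, say $x$ and $y$, are at distance at least a fixed multiple of $\log\#F$. If $F\subset\langle a\rangle$, we may replace $\log\#F$ by $\#F-1$. Indeed, $d(o_h,o_{h'})$ is the length of a conjugate of $h^{-1}h'$, infinite order mapping classes have positive stable length \cite{FLM}, and there are only finitely many possibilities for $a$ up to conjugacy in $\Gamma$.

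In some factor $\mathcal H_j$, the distance $d_j$ between the images of $x$ and $y$ is comparable to $d(x,y)$. Take medians of $x$, $y$ and a point moving along a path from $x$ to $y$. One of these medians $o'$ has $\phi_j(o')$ uniformly close to the midpoint of $[\phi_j(x),\phi_j(y)]$, and every $\phi_i(o')$ is uniformly close to $[\phi_i(x),\phi_i(y)]$. By hyperbolicity, $\phi_i(\psi B)$ lies within $R_i+O(1)$ of $\phi_i(o')$, and within $R_j-d_j/2+O(1)$ when $i=j$. Now sum over $i$ and maximise over $\psi$.
\end{proof}

\subsection{Markings and size}
From now on all graphs and paths are piecewise linear. Let $Y$ be the complement of an open disk in $S$, and let $\wt Y$ be its universal cover. There is a natural map $\wt Y\to\wt S$. Fix a system $\nu$ of $2g$ disjoint proper arcs cutting $Y$ into a disk. Lifts of these arcs, to either cover, are called \emph{leaves}.

Choose a lift to $\wt S$ of each arc, and label its translate under $h\in\pi$ by $h$. For a finite set $B$ of leaves, $r(B)$ denotes the radius of the set of labels. For an arc $J\subset Y$, let $r(J)$ be the radius of the set of leaves met by a lift of $J$.

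We will use an integer $k\geq 9g$ which depends only on $g$. It is specified in the proof of Proposition~\ref{prop:skeleton}. A \emph{marking} is an embedded graph $m$ with $\partial Y\subset m\subset Y$ which has at most $2k$ edges and whose complementary regions are disks. An example is $m_*=\nu\cup\partial Y$.

There are finitely many markings up to $\Homeo(S)$. Fix representatives, including $m_*$, and for each $m$ choose $g_m\in\Homeo(S)$ taking a representative to $m$. The \emph{$m$-size} of a path $J$ is the diameter of a lift of $g_m^{-1}(J)$ to $\wt S$. A path has bounded $m$-size if and only if its lift to $\wt S$ meets boundedly many lifts of edges of $m$. Sizes of paths in $\wt Y$ are measured after projection to $\wt S$.

\begin{lemma}\label{lem:close}
If all edges of a marking $m'$ have $m$-size at most $R$, then $|g_m^{-1}g_{m'}|$ is bounded in terms of $R$.
\end{lemma}

\begin{proof}
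Each region of $S\setminus m'$ is a disk bounded by at most $4k$ edges, so it has bounded $m$-size. Apply the consequence of Theorem~\ref{thm:militon} noted above.
\end{proof}

We will also use the following elementary fact several times.
\begin{itemize}
\item[(P)] In a locally finite family of disjoint arcs in a disk, any two properly embedded members can be joined by an embedded path which meets only these two and the members separating them. The endpoints of the path may be prescribed.
\end{itemize}

\section{States and Twisting}

\subsection{States}
\begin{definition}
A \emph{skeleton} is an embedded graph $G$ with $\partial Y\subset G\subset Y$ which has at most $k$ edges, is transverse to $\nu$, and whose complementary regions are disks and annuli. The annuli are required to be essential in $S$ and pairwise non-isotopic in $Y$.

A \emph{state} $(G,c)$ consists of a skeleton $G$ and, for each annulus $A$, two arcs $c_A$ and $c_A^\nu$ crossing $A$ with the same endpoints. The arc $c_A$ is transverse to $\nu$, and $c_A^\nu$ is disjoint from $\nu$.
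\end{definition}

An arc $c_A^\nu$ always exists: some subarc of $\nu$ crosses $A$, and we can take a parallel copy. We regard the endpoints of $c_A$ as additional vertices of $G$. A state has two markings,
\[ m=G\cup\bigcup c_A,\qquad m^\nu=G\cup\bigcup c_A^\nu. \]
We call $m$ \emph{the} marking of the state. A \emph{strip} is a lift to $\wt Y$ of an annulus of $G$, completed by its two boundary lines. One \emph{period} of a boundary line is a fundamental segment for the stabiliser of the strip.

\subsection{Angle functions}
Call $a\in\pi_1(Y)$ \emph{simple} if it is represented by a simple closed curve which is essential in $S$. A \emph{cut} for $a$ is a proper arc $\kappa\subset\wt Y$ which separates the two ends of the axis of $a$ and is disjoint from its other $\langle a\rangle$-translates. It defines a function $\theta_\kappa\colon\wt Y\to\mathbb Z$, equal to $i$ on $a^i\kappa$ and between $a^i\kappa$ and $a^{i+1}\kappa$.

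If a connected set meets at most $n$ translates of $\kappa$, then $\theta_\kappa$ has oscillation at most $n$ on it. If that set is another cut $\kappa'$, it follows that $\theta_\kappa-\theta_{\kappa'}$ has oscillation at most $n+2$ on all of $\wt Y$.

The preimage $\wt m\subset\wt Y$ of a marking contains a cut with at most $4k+1$ edges, which we call a \emph{cut of $m$}. Indeed, $\wt m$ is connected and each vertex is within $2k$ edges of $\partial\wt Y$. So some path with at most $4k+1$ edges joins boundary lines on opposite sides of the axis. A shortest such path in $\wt Y/\langle a\rangle$ lifts to a cut.

Given a state, choose a cut $\kappa^\nu$ of $m^\nu$. There is at most one $a$-invariant strip. If there is none, put $\kappa=\kappa^\nu$. If there is one, lying over $A$, then $\kappa^\nu$ crosses it exactly once, since $\kappa^\nu$ embeds in $\wt Y/\langle a\rangle$. Write $\kappa^\nu=\kappa_0\cup\wt c_A^{\,\nu}\cup\kappa_1$, and put
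\[ \kappa=\kappa_0\cup\wt c_A\cup a^j\kappa_1, \]
with the lift of $c_A$ and the integer $j$ chosen so that the endpoints match. We call $\theta=\theta_\kappa$ an \emph{angle function} of the state, and $\theta^\nu=\theta_{\kappa^\nu}$ the corresponding \emph{outer angle function}. Their difference is constant on each side of the invariant strip. Note that every edge of $\kappa$ either lies in $\wt G$, or misses all leaves, or is the edge $\wt c_A$ in the invariant strip.

\begin{lemma}\label{lem:angle}
There is a constant $k_1$, depending only on $k$, such that the following hold for every state and every simple $a$.
\begin{enumerate}[i)]
\item The functions $\theta$ and $\theta^\nu$ have oscillation at most $k_1$ on every path of at most $4k+1$ edges of $\wt G$, and on every strip which is not $a$-invariant.
\item The oscillation of $\theta$ on a path is bounded in terms of the $m$-size of the path.
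\item If the marking of a second state has edges of $m$-size at most $R$, then the difference of the two angle functions has oscillation bounded in terms of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
An edge of $\wt G$ meets at most two translates of $\kappa$ or of $\kappa^\nu$. Each edge of these cuts meets a number of strips bounded in terms of $k$, and the $\langle a\rangle$-translates of a non-invariant strip are distinct. This proves i).

The same count shows that $\kappa$ meets boundedly many translates of any cut of $m$. So in ii) and iii) we may use cuts of the markings of the states. A path of bounded $m$-size meets boundedly many translates of a cut of $m$, because this is already true in $\wt S$, where $\langle a\rangle$ acts freely. Both claims follow.
\end{proof}

\subsection{Bands and levels}
Let $\Sigma$ be a strip over $A$, and let $b$ be a generator of its stabiliser. We think of $b$ as translating to the right, and number the lifts of $c_A$ in $\Sigma$ as $c_i=b^ic_0$.

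A \emph{bundle} is a finite nonempty family of arcs in $\Sigma$, lying on distinct leaves, whose initial points lie on one boundary line and are pairwise less than a period apart. These points are its \emph{feet}, and the segment they span is its \emph{base}. The bundle \emph{has reach $n$ in the direction $b$} if its leftmost foot lies between $c_j$ and $c_{j+1}$ and all its arcs meet $c_{j+n}$. We do not require $n$ to be maximal.

Three constants $M_0,\epsilon,\lambda$ will be chosen in Lemma~\ref{lem:outer}. Let $B$ be a finite nonempty set of leaves in $\wt Y$. A \emph{terminal} for $B$ is a path $T\subset\wt G$, with a marked point $z_\ell\in T\cap\ell$ for each $\ell\in B$, of one of two kinds. It is \emph{plain} if it lies in a single edge. It is \emph{spiral} if it is the base of a bundle of reach at least $M_0$ whose feet are the $z_\ell$.

Distinguish a leaf $\ell_1\in B$, and write $\theta(T)=\theta(z_{\ell_1})$. Two terminals $T,T'$ for $B$, possibly of different states, determine a $1$-cycle for each $\ell\in B$. It runs along $\ell_1$ from $T$ to $T'$, along $T'$ to $\ell$, back along $\ell$, and then along $T$. We say that $(T,T')$ has \emph{thickness} at most $t$ with respect to $a$ if all these cycles bound in a set that meets each $\langle a\rangle$-orbit in at most $t$ points. Thickness satisfies the triangle inequality, since the cycles add.

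\begin{definition}
A \emph{band} of a state consists of a simple element $a$, angle functions $\theta,\theta^\nu$ for it, terminals $T,T'$ for a set $B$ of leaves, and a \emph{tail} $n$. Here either $n=0$, or $T'$ is spiral and its bundle has reach $n\geq M_0$ in the direction $a$. The \emph{weight} and \emph{outer weight} of the band are
\[ w=\theta(T')-\theta(T)+n,\qquad v=\theta^\nu(T')-\theta^\nu(T). \]
The band is \emph{thin} if $w\geq M_0$ and $(T,T')$ has thickness at most $\epsilon w$.

A state \emph{has level $s$} if
\begin{enumerate}
\item[(L1)] $r(e)\leq s$ for every edge $e$ of $G$, and
\item[(L2)] $r(B)+\lambda w\leq s$ for every thin band.
\end{enumerate}
\end{definition}

A bundle of reach $n\geq M_0$ gives a thin band of weight $n$ with $T=T'$. These are the only bands needed to construct the next skeleton. The other bands are there to carry (L2) through the induction.

\begin{lemma}\label{lem:outer}
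One can choose $M_0\geq20$ and $\epsilon,\lambda>0$, with $\lambda M_0\geq1$, so that (L1) implies the inequality in (L2) for all thin bands with $v\geq w/2$.
\end{lemma}

\begin{proof}
Put $\epsilon=1/(8(4k+2))$ and $\lambda=c_0/(8(4k+1))$. By Lemma~\ref{lem:angle}, at least $w/2-2k_1-1$ translates $a^i\kappa^\nu$ separate $T$ from $T'$. At most $w/8$ of them have a vertex in the set in which the cycles bound. If $M_0$ is large, at least $w/4$ translates remain.

For each of these, the segment of $\ell_1$ between the terminals has nonzero algebraic intersection with some edge $a^ie$, where $e$ is an edge of $\kappa^\nu$. This edge meets a leaf, so it lies in $\wt G$. It misses both terminals and has zero algebraic intersection with every cycle. Hence it meets every leaf of $B$.

One edge $e$ occurs for at least $w/(4(4k+1))$ values of $i$. The Radius Lemma gives $r(B)\leq s-2\lambda w+C_0$. It now suffices to take $\lambda M_0\geq\max(1,C_0)$.
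\end{proof}

The next three sections prove the following inductive step.

\begin{proposition}\label{prop:step}
There is a constant $R$ such that, for every state of level $s\geq1$ with marking $m$, there is a state of level $s-1$ whose marking has edges of $m$-size at most $R$.
\end{proposition}

\begin{convention*}
We fix a state $(G,c)$ of level $s\geq1$, called the \emph{old state}. Size means $m$-size. A quantity is \emph{bounded} if it is bounded in terms of the constants chosen so far, and $C$ denotes such a bound, which may change from line to line. One further constant $M$, the speed of untwisting, will be chosen last. No bounded quantity depends on it.
\end{convention*}

\section{Constructing Skeleta from Lassos}

A \emph{gate} is a point of $G\cap\nu$, or a lift of one. An embedded arc $J\subset Y$ is \emph{good} if
\begin{enumerate}
\item it has bounded size,
\item $r(J)\leq s-1$, and
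\item any finite nonempty set of points of a lift $\wt J\subset\wt Y$ which lie on distinct leaves can be moved along the leaves, through arcs of bounded size, to the marked points of an old terminal.
\end{enumerate}
A single bound will serve for all the arcs constructed below. Good arcs need not be transverse to $\nu$. In particular, a subarc of $\nu$ of bounded size which contains a gate is good. Subarcs of good arcs are good, and $\partial Y$ is a union of $4g$ good arcs, each containing one gate.

A \emph{lasso} at a gate $y$ is a path starting at $y$, followed by a loop which is nontrivial in $\pi_1(Y)$, such that both lie in the union of $\partial Y$ and at most three good arcs. A component of $\nu\setminus G$ is \emph{spiralling} if it lies in an annulus $A$ and a lift of it meets more than $2M_0+10$ lifts of $c_A$. All other components have bounded size.

\begin{lemma}[Lasso Lemma]\label{lem:lasso}
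There is a lasso at every gate. At an endpoint of a spiralling arc there is a lasso lying in the annulus of that arc.
\end{lemma}

\begin{proof}
Suppose first that $y$ is an endpoint of a spiralling arc $\sigma$. Lift to a strip, with $y$ between $c_0$ and $c_1$, and consider the disk between $c_{-N}$ and $c_N$, where $N=M_0+4$. We may assume that $\sigma$ first leaves this disk through $c_N$, as the other case is symmetric. Then so does $b\sigma$.

Every arc of a leaf in the disk which separates the initial arcs of $\sigma$ and $b\sigma$ joins the boundary segment $[y,by]$ to $c_N$. Use (P) to join $y$ to $by$, and cut the resulting path in two. The arcs met by either half, taken one per leaf, form a bundle of reach $M_0$. By (L2) its leaves have radius at most $s-\lambda M_0\leq s-1$. So both halves satisfy (1)--(3). Project the path to $Y$ and stop at its first self-intersection. This is the required lasso.

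\smallskip
Now let $y$ be any gate. Follow its leaf in $\wt S$ until it ends, or reaches a spiralling arc, or has met $N_2$ distinct lifted edges of $G$, where $N_2$ is a constant to be chosen. The resulting arc $\sigma$ has bounded size, so it is good. In the first two cases we are done, so assume that we are in the third.

Choose $L$ with $c_0\log L\geq C_0+1$. The arc $\sigma$ defines a path in the graph dual to the preimage of $m^\nu$, and this dual graph has bounded valence. Hence, for a suitable constant $N_1$, any subarc meeting $N_1$ edges contains an arc which joins two edges $u,u'$ at dual distance greater than $2kL$ and meets them only at its endpoints. The $1$-chain of its dual path has support of size at least $2kL$. So this arc has nonzero algebraic intersection with $L$ lifts of a single edge $e$ of $G$, all different from $u$ and $u'$. Its size is bounded independently of $N_2$.

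If $N_2$ is large, $\sigma$ contains such arcs starting on many different edges. After translating by distinct elements of $\pi$, many of them join the same pair $u,u'$. These translates are disjoint and lie in a disk of bounded size. That disk meets boundedly many vertices and boundedly many lifts of $S\setminus Y$. So for $N_2$ large, two of the translates are parallel. That is, together with subarcs of $u$ and $u'$ they bound a rectangle containing no vertex and no lift of $S\setminus Y$.

Use (P) to join these two sides by an arc $J$ in the rectangle. Every arc of a leaf that $J$ meets there runs from $u$ to $u'$. It therefore has the same algebraic intersections as the sides, and meets the same $L$ lifts of $e$. By (L1) and the Radius Lemma, $r(J)\leq s-1$. The rectangle lifts to $\wt Y$, so (3) holds with a plain terminal on $u$.

Since $J$ joins two different translates of $\sigma$, the projection of $\sigma\cup J$ carries a nontrivial loop. If the projection of $J$ is not embedded, we stop it at its first self-intersection, which also closes a nontrivial loop. In either case we obtain a lasso.
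\end{proof}

Different lassos may intersect many times, so we need to pass to a subgraph.

\begin{lemma}\label{lem:extract}
A connected union $W$ of $n$ embedded arcs in $Y$ contains a connected graph $H$ such that $\pi_1(H)$ and $\pi_1(W)$ have the same image in $\pi_1(Y)$, each edge of $H$ lies in one of the arcs, and the number of edges is bounded in terms of $n$ and $g$. If $\partial Y$ is a union of some of the arcs, we may take $\partial Y\subset H$.
\end{lemma}

\begin{proof}
Start with $H$ equal to a point or to $\partial Y$. Suppose that the images differ. Then a lift of $W$ to $\wt Y$ contains at least two lifts of $H$. Each lifted arc is joined to some lift of $H$ by a chain of at most $n$ lifted arcs. So two different lifts of $H$ are joined by a path made of at most $2n$ subarcs, whose interior misses the preimage of $H$.

Project this path to the cover of $Y$ corresponding to $\pi_1(H)$, and erase its loops. Each subarc is embedded, so this can be done without increasing their number. Then project to $Y$, stop at the first self-intersection if there is one, and add the result to $H$. This enlarges the image of $\pi_1(H)$. The successive images are fundamental groups of nested essential subsurfaces, so the number of steps is bounded in terms of $g$.
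\end{proof}

\begin{proposition}\label{prop:skeleton}
There is a skeleton $G'$ all of whose edges are good.
\end{proposition}

\begin{proof}
We build a union $W$ of good arcs, starting with $W=\partial Y$. Every component of $W$ will carry a nontrivial loop of $Y$, so the complementary regions are $\pi_1$-injective.

A \emph{test set} is a good subarc of $\nu$, possibly a point, together with a lasso at one or both of its endpoints. Suppose that a region $U$ of $Y\setminus W$ has nonabelian fundamental group. We claim that some test set $W_1$ \emph{cuts} $U$, meaning that no component of $U\setminus W_1$ carries all of $\pi_1(U)$.

Suppose not, and choose a lift $\wt U$. The components of $\wt Y\setminus\wt U$ have pairwise disjoint limit sets at infinity. Call these components \emph{sides}. If $U'\subset U$ carries all of $\pi_1(U)$, then each component of $\wt Y\setminus\wt U'$ contains exactly one side and has the same limit set. Consider a lift of a test set, in which each loop is lifted to a line. It is connected and misses some such $\wt U'$. So the endpoints of its lines lie in the limit set of one side, and it meets no other side. In particular, all lassos at a given gate of $\wt Y$ determine the same side.

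Consecutive gates on a leaf also determine the same side. If the arc between them is not spiralling, it is part of a test set. If it is spiralling, the Lasso Lemma gives lassos at its two ends whose lines have the same endpoints. By (3), every point of $\wt W$ on a leaf is joined to a gate by a good subarc of that leaf. Hence all points of $\wt W$ on a given leaf that belong to a side belong to the same side. But $\nu$ cuts $Y$ into a disk, so some arc of a leaf in $\wt U$ joins two different sides. This contradiction proves the claim.

Add a cutting test set to $W$ and repeat. Each step adds at most seven good arcs, and properly shrinks the union of the nonabelian regions up to isotopy. After a number of steps bounded in terms of $g$, all regions are disks or annuli.

Apply Lemma~\ref{lem:extract} to each component of $W$. The regions of the resulting graph are still disks and annuli. If two annuli are isotopic in $Y$, delete the part of the graph between them. If an annulus is inessential in $S$, add an arc which crosses it and misses $\nu$. This arc is good, because it lifts into a disk of $\wt S$ whose boundary has bounded size. Finally, perturb the graph to be transverse to $\nu$. Under a small perturbation an edge meets no new leaves, and its intersection points with leaves stay close to previous ones. So the edges remain good.

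The number of edges has been bounded in terms of $g$ alone, without reference to $k$ or to any size. We take $k$ to be at least this bound.
\end{proof}

\section{The Transfer Lemma}

Fix $G'$ as in Proposition~\ref{prop:skeleton}, and choose arcs $c_A^\nu$ for its annuli. Each annulus $A$ of $G'$ is crossed by an embedded arc of the old marking $m$. Slide the ends of this arc along the boundary of $A$, by less than a full turn, to the endpoints of $c_A^\nu$. The resulting arcs $c_A^\circ$ have bounded size and define a state $(G',c^\circ)$. By Lemma~\ref{lem:angle}, its angle functions $\theta^\circ$ differ from the old angle functions $\theta$ by functions of bounded oscillation.

To verify (L2) on $G'$, we will turn its terminals into old terminals. The main case is the following.

\begin{lemma}[Transfer Lemma]\label{lem:transfer}
There is a bounded integer $K$ with the following property. Let $T$ be the base of a bundle of $(G',c^\circ)$ with reach $n\geq K$ in the direction $b$. Let $\theta$ be an old angle function for $b$ which vanishes at the leftmost foot. Then there are an old terminal $T^*$ for the same leaves, and a number $n^*$ which is either $0$ or a reach of its bundle in the direction $b$ with $n^*\geq M_0$, such that:
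\begin{enumerate}[i)]
\item $\theta(T^*)\leq n+K$ and $\theta(T^*)+n^*\geq n-K$;
\item $(T,T^*)$ has bounded thickness with respect to every simple element;
\item either the marked points of $T^*$ lie on the arcs of the given bundle, or $|\theta(T^*)|\leq K$ and a path of bounded size joins $T^*$ to $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the strip of $G'$ containing the bundle, drawn with the feet at the bottom. Number the arcs $\sigma=\sigma_1,\dots,\sigma_q$ from left to right, and let $z$ be the foot of $\sigma$. Let $\Sigma$ denote the $b$-invariant old strip, if there is one.

In every case below, the cycles will bound in a subset of $\Sigma\cup\Sigma'$ which meets each $\langle b\rangle$-orbit in boundedly many points. This gives ii). Indeed, for simple $a\neq b^{\pm1}$, the whole of $\Sigma\cup\Sigma'$ meets each $\langle a\rangle$-orbit in boundedly many points.

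The cut $\kappa$ defining $\theta$ has a subarc $\gamma$ crossing $\Sigma'$. Put $\gamma_i=b^i\gamma$, so that $\theta=i$ on $\gamma_i$. Since $\theta-\theta^\circ$ has bounded oscillation, there is a bounded $C$ such that the following holds for $C\leq i\leq n-C$. The period $[z,bz]$ lies to the left of $\gamma_{i-1}$, every $\sigma_j$ reaches $\gamma_{i+2}$, and $\theta\leq i+C$ on the part of $\Sigma'$ to the left of $\gamma_{i+1}$. We use the indices
\[ i_0=n-C-K_1\ \leq\ i\ \leq\ n-C. \]
The constant $K_1$ is chosen at the end of the proof, and $K$ is then taken much larger than $K_1$.

\smallskip\noindent\emph{Channels.}
Let $y_i$ be the first point of $\sigma$ on $\gamma_i$. The arc $b\sigma$ starts in the disk cut off by $\sigma[z,y_i]$ and $\gamma_i$. So its first point $by_{i-1}$ on $\gamma_i$ lies below $y_i$. It follows that the intervals
\[ I_i=b^{-i}[by_{i-1},y_i]\subset\gamma \]
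have disjoint interiors.

Descend $\gamma_i$ from $y_i$ to the next point $y_i'$ on a translate $b^j\sigma[z,y_i]$, and call this segment $e_i$. Since $y_i$ is a first intersection point, $j\geq1$. The segment $e_i$ closes up a subarc of $\sigma$ to a simple loop of degree $j$ in the annulus $\Sigma'/\langle b\rangle$. Hence $j=1$. Let $Q_i$ be the disk bounded by $[z,bz]$, $\sigma[z,y_i]$, $e_i$ and the part of $b\sigma$ ending at $y_i'$. We call it the \emph{channel} of $\sigma[z,y_i]$. It is the annulus below the loop, cut open along $\sigma$, so its translates have disjoint interiors. It lies to the left of $\gamma_{i+1}$.

Each $\sigma_j$ with $j\geq2$ enters $Q_i$ at its foot, and must leave through $e_i$. When working in $Q_i$ we truncate $\sigma_j$ at this exit. It then separates $\sigma$ from $b\sigma$ in $Q_i$.

If some $I_i$ lies in an edge of $\wt G$, then $e_i$ is a plain terminal with $\theta=i$. The cycles bound in $Q_i$, and we are done. So assume that this does not happen. At most $4k+2$ of the $I_i$ contain a vertex of $\kappa$, and we discard those indices. The other $I_i$ meet a leaf. They therefore lie in the edge of $\kappa$ which crosses $\Sigma$.

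\smallskip\noindent\emph{Case 1: some $\sigma_j$ reaches $\gamma_{i_0}$ without meeting $\wt G$.}
Let $Q$ be the channel of this initial arc, and let $e$ be its closing segment. The arc ends on $\kappa$ at a point outside $\wt G$, up to translation, so it lies in $\Sigma$. So does $e$.

Since $G'$ is good, each foot is joined to $\wt G$ by an arc of its leaf of bounded size. We call these arcs \emph{short}. As $i_0$ is large, the short arc of $\sigma_j$ runs backwards, and extends $\sigma_j$ to $\partial\Sigma$. No short arc meets a translate of $e$. To do so it would have to traverse a translate of $Q$, along which $\theta$ changes by about $i_0$.

The extended arc and $e$ therefore define a channel $Q^+$ in $\Sigma$. Both $Q$ and $Q^+$ lie on the side of the closing loop to which the initial part of $\sigma_j$ is attached. So they lie on the same side of $e$.

Every translate of an arc of the bundle crosses a translate of $Q$. Read it backwards from the closing segment, continuing along its short arc if necessary. It cannot return to that segment, so it stays in the corresponding translate of $Q^+$ until it meets $\wt G$ on the bottom of that channel. The new feet occur in the same order as the points on the closing segments, and hence in the same order as the original feet. The new feet of $\sigma_1,\dots,\sigma_q$ are therefore pairwise less than a period apart.

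We obtain an old bundle whose base $T^*$ is joined to $T$ by a short arc, and whose reach differs from $i_0$ by a bounded amount. The cycles bound in the union of two translates of $Q$ and two translates of $Q^+$. This proves the lemma in Case 1.

\smallskip\noindent\emph{Case 2: every $\sigma_j$ meets $\wt G$ by the time it reaches $\gamma_{i_0}$.}
Fix a remaining index $i$, and let $\delta_i$ be the arc $\gamma_i\cap\operatorname{int}\Sigma$. Let $\Omega$ be the component of $\operatorname{int}\Sigma'\setminus(\wt G\cup\gamma_i)$ adjacent to $\delta_i$ on the left. It lies in $\Sigma$. It is a disk, being a component of an intersection of two simply connected planar domains. Call an arc of a leaf \emph{long} if it is properly embedded in $\Omega$ and has exactly one end on $\delta_i$.

The last arc $\xi_1$ of $\sigma[z,y_i]$ in $\Omega$ is long. Let $\xi'$ be the next long arc below it which lies in a translate of $\sigma[z,y_i]$. This exists and ends in $b^iI_i$, because the arc of $b\sigma$ arriving at $by_{i-1}$ is long.

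Apply (P) in $\Omega$ to the arcs cut out by the translates of $\sigma[z,y_i]$ and by the truncated $\sigma_j$. Only long arcs can separate $\xi_1$ from $\xi'$. We get a path $\omega$ from $\xi_1$ to $\xi'$ whose interior misses the translates of $\sigma[z,y_i]$, and which meets the truncated $\sigma_j$ only in long arcs.

The path $\omega$ starts into $Q_i$ and cannot leave it. So it ends on $\sigma$ or on $b\sigma$. It does not end on $\sigma$, since $\xi'$ reaches $\gamma_i$ below $y_i$. Hence $\omega$ crosses each $\sigma_j$ with $j\geq2$ in a long arc $\xi_j\subset Q_i$. By the assumption of Case 2, the end of $\xi_j$ away from $\delta_i$ lies on $\wt G$, and so on $\partial\Sigma$. The same holds for $\xi_1$. Call these the \emph{outer ends}.

The union of $\xi_1,\dots,\xi_q$ and $\omega$, with a small final segment of $\omega$ removed, is a connected subset of $\Sigma$ disjoint from its translates. Consequently, two outer ends on the same boundary line are less than a period apart.

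Now let $i$ vary. The arcs $b^{-i}\xi_j$ are pairwise disjoint. They all leave the arc $\gamma\cap\operatorname{int}\Sigma$ on the same side, without returning to it, and those for a given $i$ leave from $I_i$. Their outer ends occur in the same cyclic order on the circle formed by $\partial\Sigma$ and the two ends of $\Sigma$. So, with at most two exceptions for $i$, the outer ends for a given $i$ lie on one boundary line, and the segments they span for different $i$ are disjoint.

For these $i$, the arcs $\xi_j$ form an old bundle with base $T_i$, and $\theta\leq i+C+1$ on $T_i$. The cycles for $(T,T_i)$ bound in the union of $Q_i$ and the disks of $\Sigma$ enclosed by $\omega$, the $\xi_j$ and $T_i$. The union of these last disks is disjoint from its translates, so the thickness is bounded.

All the $\xi_j$ end on $\delta_i$, where $\theta=i$. If this gives one of the bundles reach at least $M_0$, take its base as a spiral terminal $T^*$. Then $\theta(T^*)+n^*\geq i$, and we are done. Otherwise, the disjoint segments $b^{-i}T_i$ all lie in the part of $\partial\Sigma$ where $-M_0\leq\theta\leq C+1$. This part contains boundedly many vertices. If $K_1$ is large enough, some $T_i$ contains no vertex. It is then a plain terminal with $\theta(T_i)\geq i-M_0$, as required.
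\end{proof}

\begin{corollary}\label{cor:transfer}
Let $\theta$ be an old angle function for a simple element $a$. Let $T$ be a plain terminal on $G'$, or the base of a bundle of $(G',c^\circ)$ with reach at least $K$. Then there are old terminals $T^-$ and $T^+$ for the same leaves such that
\[ \theta(T^-)\leq\theta(T)+C,\qquad \theta(T^+)\geq\theta(T)-C, \]
and $(T,T^\pm)$ has bounded thickness with respect to $a$.
\end{corollary}

\begin{proof}
If $T$ is plain, use property (3) of good arcs. The cycles have bounded size, and the change in $\theta$ is bounded by Lemma~\ref{lem:angle}. Since $\wt Y\to\wt S$ is open on the interior, the regions enclosed by the cycles also have bounded size. This bounds the thickness.

Otherwise, let $b$ be the direction of the bundle, and apply the Transfer Lemma with $n=K$. If $b\neq a^{\pm1}$, then $\theta$ has bounded oscillation on the strip of the bundle. By iii) we may take $T^-=T^+=T^*$.

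If $b=a$, then $T^*$ serves as $T^-$ by i). It also serves as $T^+$, unless $\theta(T^*)-\theta(T)$ is very negative. In that case iii) shows that the bundle has reach $K$ in the direction $a^{-1}$ as well. The Transfer Lemma in that direction then gives $T^+$. The case $b=a^{-1}$ is symmetric.
\end{proof}

\section{Untwisting and the Distance Formula}

\subsection{Untwisting}
Let $A$ be an annulus of $G'$ with strip $\Sigma'$, and let $b$ generate its stabiliser. Choose piecewise linear functions $\alpha,\beta\colon\Sigma'\to\mathbb R$ which increase by $1$ under $b$, and whose integer level sets are the lifts of $c_A^\circ$ and $c_A^\nu$ respectively. We choose them monotone on the boundary, and so that $\tau=\alpha-\beta$ takes constant integer values $\tau_0,\tau_1$ on the two boundary lines.

Let $M\geq K$ be an integer. Let $\Phi\colon\mathbb R\to\mathbb R$ be the continuous function with $\Phi(\tau_0)=\tau_0$ which has slope $0$ within distance $M$ of $\{\tau_0,\tau_1\}$ and slope $1$ elsewhere. For $u\in\{\tau_0,\tau_1\}$ we have
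\begin{equation}\label{eq:gain}
\Phi(t)>\Phi(u)\quad\Longrightarrow\quad t-u\geq\Phi(t)-\Phi(u)+M.
\end{equation}
Put $\alpha'=\beta+\Phi\circ\tau$. The set $\{\alpha'=0\}$ contains an arc crossing $\Sigma'$. This arc is disjoint from its translates, so it projects to an arc $c'_A$ with the same endpoints as $c_A^\nu$. We perturb it slightly to be transverse to $\nu$. The construction is symmetric in $b$ and $b^{-1}$.

This defines a state $(G',c')$. A fundamental domain of $\Sigma'$ between consecutive lifts of $c_A^\circ$ has bounded size, and $|\alpha'-\alpha|\leq4M$. So the edges of the new marking have size bounded in terms of $M$.

Consider a bundle of $(G',c')$ with reach $n\geq M_0$ in the direction $b$, whose feet lie on a boundary line where $\tau=u$. Let $j=\lfloor\beta\rfloor$ at its leftmost foot. The arcs of the bundle miss the lifts of $c_A^\nu$, so $j<\beta<j+2$ along them. Each arc has a point where $\alpha'\geq j+\Phi(u)+n-1$. At this point $\Phi(\tau)\geq\Phi(u)+n-3$. Let $u^*$ be the least number with
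\begin{equation}\label{eq:tip}
\Phi(u^*)=\Phi(u)+n-3.
\end{equation}
It is an integer, and each arc has a point where $\alpha\geq j+u^*$. So the bundle has reach $n^\circ=u^*-u$ in the state $(G',c^\circ)$. By \eqref{eq:gain}, $n^\circ\geq M$. In particular, Corollary~\ref{cor:transfer} applies to every terminal of $(G',c')$.

\begin{proof}[Proof of Proposition~\ref{prop:step}]
We show that $(G',c')$ has level $s-1$ if $M$ is large. Condition (L1) holds because the edges of $G'$ are good.

Consider a thin band of $(G',c')$, with element $a$, leaves $B$, terminals $T,T'$, tail $n$, weight $w$ and outer weight $v$. If $v\geq w/2$, then Lemma~\ref{lem:outer} applies. So assume that $v<w/2$. Then $v\neq w$, so $G'$ has an $a$-invariant strip. Use the notation above with $b=a$, and let $u_0,u_1\in\{\tau_0,\tau_1\}$ be the values belonging to the sides of the strip on which $T$ and $T'$ lie. By the construction of angle functions,
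\[ w=v+\Phi(u_1)-\Phi(u_0)+n,\qquad \theta^\circ(T')-\theta^\circ(T)=v+u_1-u_0. \]

If $n=0$, put $u^*=u_1$. Otherwise define $u^*$ by \eqref{eq:tip} with $u=u_1$. In both cases put $n^\circ=u^*-u_1$. We have $\Phi(u^*)-\Phi(u_0)\geq w-v-3>0$, so \eqref{eq:gain} gives
\[ \theta^\circ(T')-\theta^\circ(T)+n^\circ=v+u^*-u_0\geq w+M-3. \]

Replace $T$ by the old terminal $T^-$ of Corollary~\ref{cor:transfer}. If $n=0$, replace $T'$ by $(T')^+$. Otherwise, replace $T'$ and its tail by the terminal and tail given by the Transfer Lemma for the reach $n^\circ$. Since $\theta-\theta^\circ$ has bounded oscillation, we obtain an old band with the same leaves $B$. It has weight at least $w+M-C$ and thickness at most $\epsilon w+C$, where $C$ does not depend on $M$.

Choose $M$ so that $\epsilon(M-C)\geq C$ and $\lambda(M-C)\geq1$. The old band is then thin, and (L2) for the old state gives
\[ r(B)+\lambda w\leq s-\lambda(M-C)\leq s-1.\qedhere \]
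\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
After multiplying $f$ on both sides by elements of bounded length, we may assume that it is piecewise linear, preserves $Y$, and takes $m_*$ to a graph $G_0$ transverse to $\nu$. This changes $|f|$ and $\|f\|$ by bounded amounts.

Fix a lift $\wt f$, and let $\psi\in\Gamma$ be the automorphism it induces. Enlarge $D$ to a fixed compact set $D'$ containing the leaves labelled $1$ and a lift of each edge of $m_*$. If $\wt f(D')$ meets a leaf labelled $h$, then $h^{-1}\wt f(D')$ meets $D'$. So $h^{-1}\psi$ agrees with some $f_x$ up to multiplication on both sides by elements of a fixed finite set. All such labels $h$ therefore lie within $\|f\|+C$ of $\psi$.

Hence $G_0$ satisfies (L1) for some $s_0\leq C\|f\|+C$. It has no annuli, so every band has $v=w$. By Lemma~\ref{lem:outer}, $G_0$ is a state of level $s_0$.

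Apply Proposition~\ref{prop:step} $\lfloor s_0\rfloor$ times. We reach a state of level less than $1$, with skeleton $G$ and marking $m$. By Lemma~\ref{lem:close}, $|f^{-1}g_m|\leq C's_0+C'$ for a constant $C'$ independent of $f$.

It remains to bound $|g_m|$. By (L1), each lift of an edge of $G$ to $\wt S$ meets boundedly many leaves. There are no spiralling arcs, since one would give a thin band with $\lambda w\geq1$. So a leaf that meets a lift of some $c_A$ also meets one of boundedly many nearby lifted edges of $G$. Thus every lifted edge of $m$ meets boundedly many leaves, and has bounded $m_*$-size. By Lemma~\ref{lem:close}, $|g_m|$ is bounded.
\end{proof}

\section{Applications to the Growth of Powers}

We need the following result of Garc\'ia-Sassi, Guih\'eneuf and Lessa.

\begin{theorem}[{\cite[Theorems B--E]{GGL}}]\label{thm:tracking}
Let $f\in\Homeo_0(S)$, and let $\rho$ be an ergodic invariant probability measure whose almost sure speed $v=\lim d(\wt x,\wt f^n\wt x)/n$ is positive. Then for almost every $x$ there is a geodesic $\gamma_x$ with $d(\wt f^n\wt x,\gamma_x(vn))=o(n)$. Either the projection of $\gamma_x$ to $S$ is almost surely a leaf of a minimal geodesic lamination, or $f$ has a rotational horseshoe, and hence a non-contractible periodic orbit.
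\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $F_n(x)$ be the largest length of an automorphism induced by a lift of $f^n$ that sends some lift of $x$ in $\overline D$ into $\overline D$. These functions are upper semicontinuous, and they satisfy $F_{n+l}\leq F_n+F_l\circ f^n$. They differ from $|(f^n)_x|_\Gamma$ by a bounded amount. For such a sequence, the semi-uniform subadditive ergodic theorem \cite[Theorem A.3]{Morris} states that
\[ \lim_{n\to\infty}\frac1n\max_xF_n(x)=\max_{\rho\text{ ergodic}}\ \lim_{n\to\infty}\frac1n\int F_n\,d\rho. \]
Together with Theorem~\ref{thm:main}, this proves i).

\smallskip
Infinite order mapping classes have positive stable length \cite{FLM}. So for ii) we may pass to a power and assume that $f\in\Homeo_0(S)$. Then $(f^n)_x=h_n^{-1}$, where $h_n\in\pi$ is defined by $\wt f^n\wt x\in h_nD$. If the orbit of $x$ follows a closed geodesic at positive speed, then $h_n$ is within $o(n)$ of a linearly growing power of a fixed nontrivial element of $\pi$. By \cite{FLM} again, $\|f^n\|$ grows linearly.

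Conversely, suppose that the stable length is positive. By i), some ergodic measure $\rho$ has positive drift. The inclusion $\pi\to\Gamma$ is Lipschitz, so $\rho$ has positive speed $v$. A non-contractible periodic orbit follows a closed geodesic at positive speed. By Theorem~\ref{thm:tracking}, it therefore remains to exclude that a typical $\gamma_x$ projects to a leaf of a minimal lamination without closed leaves.

In that case, given $L$, choose a transversal so short that all return times of the leaf are at least $L$. By minimality they are also bounded above. Collapse the transversal to the base point. The first-return arcs become simple loops which meet only there. Up to the action of $\Gamma$, there are finitely many systems of homotopy classes of such loops. So one element of $\Gamma$ conjugates all of them into a fixed finite subset of $\pi$, which does not depend on the transversal. It follows that
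\[ |h_n|_\Gamma\leq C\,\frac{vn}{L}+o(n), \]
with $C$ independent of $L$. Letting $L\to\infty$ shows that $\rho$ has zero drift, a contradiction.
\end{proof}

\begin{thebibliography}{BHW24}

\bibitem[BBF15]{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015).

\bibitem[BHW22]{BHW1} J.~Bowden, S.~Hensel and R.~Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[BHW24]{BHW2} J.~Bowden, S.~Hensel and R.~Webb, \emph{Towards the boundary of the fine curve graph}, arXiv:2402.18948.

\bibitem[FLM01]{FLM} B.~Farb, A.~Lubotzky and Y.~Minsky, \emph{Rank-1 phenomena for mapping class groups}, Duke Math. J. \textbf{106} (2001).

\bibitem[GG04]{GG} J.-M.~Gambaudo and \'E.~Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems \textbf{24} (2004).

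\bibitem[GGL23]{GGL} A.~Garc\'ia-Sassi, P.-A.~Guih\'eneuf and P.~Lessa, \emph{Geodesic tracking and the shape of ergodic rotation sets}, arXiv:2312.06249.

\bibitem[HP21]{HP} M.~Hagen and H.~Petyt, \emph{Projection complexes and quasimedian maps}, arXiv:2108.13232.

\bibitem[HLR25]{HLR} S.~Hensel and F.~Le Roux, \emph{Rotation sets and axes in the fine curve graph for torus homeomorphisms}, arXiv:2509.26156.

\bibitem[JL26]{JL} Y.~Jia and Y.~Long, \emph{Fine projection complex and subsurface homeomorphisms with positive stable commutator length}, arXiv:2604.12974.

\bibitem[Kla22]{Klarreich} E.~Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. \textbf{16} (2022).

\bibitem[MR18]{MR} K.~Mann and C.~Rosendal, \emph{Large-scale geometry of homeomorphism groups}, Ergodic Theory Dynam. Systems \textbf{38} (2018).

\bibitem[MM99]{MM1} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999).

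\bibitem[MM00]{MM2} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[Mil14]{Militon} E.~Militon, \emph{Distortion elements for surface homeomorphisms}, Geom. Topol. \textbf{18} (2014).

\bibitem[Mor13]{Morris} I.~Morris, \emph{Mather sets for sequences of matrices and applications to the study of joint spectral radii}, Proc. London Math. Soc. \textbf{107} (2013).

\end{thebibliography}

\end{document}
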